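\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\lap}{\Delta}
\newcommand{\haus}{\mathcal H}
\newcommand{\dom}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Rem}{\medskip\noindent{\bf Remark:}\ }

\begin{document}

\title{The Singular Set of Stable Solutions of the Equation $\lap u=\frac1u$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
{\footnotesize We prove that the singular set of a stable solution of $\lap u=\frac1u$ in a domain of $\RR^n$ has locally finite $(n-7)$-dimensional measure, and is a real analytic $(n-7)$-dimensional manifold outside a closed set of dimension at most $n-8$. Both dimensions are optimal. We also prove a universal weak $L^7$ estimate for $1/u$, and show that every stable solution on $\RR^7$ is radial.}

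\section{Introduction}

The equation
\begin{equation}\label{eq}
\lap u=\frac1u
\end{equation}
is a semilinear model for the symmetric minimal surface equation \cite{FS}, in which the zeros of a solution give singular points of a minimal hypersurface. Its variational integral is $\int\frac12|Du|^2+\log u$, and the second variation is nonnegative when
\begin{equation}\label{stab}
\int_\Omega\frac{\zeta^2}{u^2}\le\int_\Omega|D\zeta|^2\qquad\hbox{for all }\zeta\in C_c^\infty(\Omega).
\end{equation}
By a \emph{stable solution} on an open set $\Omega\subset\RR^n$, $n\ge2$, we mean a function $u\ge0$, with $u$ and $1/u$ locally integrable, which satisfies (\ref{eq}) as a distribution and satisfies (\ref{stab}). Limits of positive stable solutions belong to this class. Such a $u$ is continuous, and is smooth off its \emph{singular set} $\Sigma=\{u=0\}$. The basic examples are
\begin{equation}\label{examples}
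u(x)=\Big(\frac{x_1^2+\cdots+x_k^2}{k-1}\Big)^{1/2},\qquad 7\le k\le n,
\end{equation}
which are stable by Hardy's inequality.

Meadows \cite{Me} proved that a limit of positive stable solutions has no singular points if $n\le6$. In general he obtained $1/u\in L^p_{loc}$ for $p<4+2\sqrt2$, and $\dim_\haus\Sigma\le n-4-2\sqrt2$. Ma and Wei \cite{MW} extended the integral estimates to other negative powers. The recent theory of Figalli and Franceschini \cite{FF} covers general convex nonlinearities, and for (\ref{eq}) it gives the same bound $n-4-2\sqrt2$. For stationary solutions of $\lap u=u^{-p}$ with $p>1$, D\'avila, Wang and Wei \cite{DWW} and Wang and Zhang \cite{WZ} obtained dimension bounds and rectifiability in codimension two.

Our main results give the optimal size of $\Sigma$ and describe its structure.

\begin{thm}\label{volume}
Let $n\ge7$ and let $u$ be a stable solution on $B_{2\rho}\subset\RR^n$. Then for every $t>0$,
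$$\big|\{u<t\}\cap B_\rho\big|\le C(n)\rho^{n-7}t^7.$$
\end{thm}

\begin{corollary}\label{measure}
Under the same hypotheses $\haus^{n-7}(\Sigma\cap B_\rho)\le C(n)\rho^{n-7}$, and $1/u$ and $D^2u$ belong to weak $L^7(B_\rho)$.
\end{corollary}

\begin{thm}\label{analytic}
Let $n\ge8$ and let $u$ be a stable solution on $\Omega\subset\RR^n$. There is a relatively closed set $\Sigma'\subset\Sigma$ with $\dim_\haus\Sigma'\le n-8$ such that $\Sigma\setminus\Sigma'$ is an embedded real analytic submanifold of dimension $n-7$.
\end{thm}

\begin{thm}\label{seven}
If $n=7$, every singular point $x_0$ of a stable solution is isolated, and $u=|x-x_0|/\sqrt6+O(|x-x_0|^{1+\beta})$ for an absolute constant $\beta>0$. Every stable solution on all of $\RR^7$ is radially symmetric about some point.
\end{thm}

The example $k=7$ in (\ref{examples}) shows that the exponents in Theorem~\ref{volume} and Corollary~\ref{measure} are optimal, and that $1/u$ need not be in $L^7_{loc}$. The example $k=8$ shows that the bound for $\Sigma'$ is optimal. We also free the lower bound of \cite{Me} from its dependence on the domain and on the regularity of the boundary data.

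\begin{thm}\label{lower}
Let $2\le n\le6$, let $\Omega$ be any bounded open set, and let $u$ be a stable solution with $\liminf_{x\to\partial\Omega}u\ge\epsilon>0$. Then $u\ge c(n)\epsilon$ on $\Omega$, where $c(n)>0$.
\end{thm}

The bound $\dim_\haus\Sigma\le n-7$ alone follows from Section~\ref{basicsec} by standard dimension reduction; compare K.~Wang \cite{KW}, who treats partial regularity and radial symmetry for positive powers. The finer results need more. In Section~\ref{conesec} we classify the stable cones in $\RR^7$. In Sections~\ref{cylsec} and~\ref{volsec} we study solutions near the resulting cylinder. The general plan there comes from the work of Simon \cite{S1,S2} and Sz\'ekelyhidi \cite{Sz1,Sz2} on minimal hypersurfaces, and the use of a drop in density comes from Naber and Valtorta \cite{NV}.

Theorem~\ref{analytic} is proved in Sections~\ref{holosec} and~\ref{analsec}. The difficulty is that $\Sigma$ may have gaps. For minimal hypersurfaces gaps do occur \cite{Sz2,HS}, and in a smooth ambient metric the singular set can be an arbitrary closed subset of a plane \cite{S3}. Related regularity results are \cite{Hi}, on singular strata of class $C^{1,\alpha}$, and \cite{FZ}, where most of the singular set in the obstacle problem is covered by a smooth manifold. We assume nothing about gaps. We measure them by holomorphic functions, produced by a Newton iteration, and apply a three circles inequality to these functions.

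\section{Basic Facts and Lower Bounds in Low Dimensions}\label{basicsec}

If $u$ is a stable solution, so is $u_{x,\rho}=\rho^{-1}u(x+\rho\,\cdot)$. Unless we say otherwise, constants depend only on $n$.

\begin{lemma}\label{compact}
A stable solution is locally Lipschitz and in $W^{2,2}_{loc}$. With $\delta=\dist(x,\partial\Omega)$, it satisfies on $\{u>0\}$
$$|Du|\le C(1+u/\delta),\qquad |D^2u|\le C(1/u+u/\delta^2).$$
On a connected $\Omega$, a sequence of stable solutions which is bounded at one point has a subsequence converging locally uniformly and in $W^{1,2}_{loc}$ to a stable solution. The logarithms converge in $L^1_{loc}$.
\end{lemma}

\begin{proof}
By (\ref{stab}), $\int_{B_\rho}u^{-2}\le C\rho^{n-2}$ if $B_{2\rho}\subset\Omega$. Hence $u\in W^{2,2}_{loc}$ and $\int_{B_\rho}1/u\le C\rho^{n-1}$. If $B_4\subset\Omega$, the Newtonian potential of $\chi_{B_1}/u$ is therefore bounded in $C^{0,1/2}(B_1)$. It differs from $u$ by a harmonic function which is bounded on one side. Harnack's inequality gives
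$$|u(x)-u(0)|\le C(1+u(0))|x|^{1/2}\qquad\hbox{on }B_{1/2}.$$
If $u(0)\ge1$, then $u$ is comparable to $u(0)$ on a ball of fixed radius, so $|Du(0)|+|D^2u(0)|\le Cu(0)$. Applying this to $u_{x,\rho}$ with $\rho=\min(u(x),\delta/4)$ proves the estimates. Compactness follows, since the $L^2$ bound makes $1/u$ and $\log u$ uniformly integrable and bounds $D^2u$ in $L^2_{loc}$.
\end{proof}

The next lemma is a truncated form of the integral estimate in \cite{Me}.

\begin{lemma}\label{integral}
Let $u$ be stable on $\Omega$, and set $v=\min(u,1)$ on $\Omega$ and $v=1$ elsewhere. If $0\le\zeta\in C^1_c(\RR^n)$ and $\{u\le1\}\cap\operatorname{spt}\zeta$ is compact in $\Omega$, then
$$\int(\zeta/v)^{13/2}\le C\int(\zeta+|D\zeta|)^{13/2}.$$
In particular $\Sigma$ is empty if $n\le6$.
\end{lemma}

\begin{proof}
Let $q=9/4$, so that $q^2<2q+1$. Replace $v$ by $\min(u+\epsilon,1)$ on $\Omega$, and put
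$$X=\int\zeta^2v^{-2q-2}|Dv|^2,\quad Y=\int_{\{v<1\}}\zeta^2v^{-2q}u^{-2},\quad Z=\int v^{-2q}(\zeta^2+|D\zeta|^2).$$
Testing (\ref{eq}) with $\zeta^2(v^{-2q-1}-1)$ gives $(2q+1)X\le Y+2\sqrt{XZ}$. Next test (\ref{stab}) with $\zeta(v^{-q}-1)$. Treating $\{v<\kappa\}$ and $\{v\ge\kappa\}$ separately, where $2\epsilon<\kappa<1$, we get
$$\sqrt Y\le(1-\kappa)^{-1}(q\sqrt X+\sqrt Z)+2\kappa^{-1}\sqrt Z.$$
For a small fixed $\kappa$ these give $Y\le CZ$, so $\int\zeta^2v^{-2q-2}\le CZ$. Replace $\zeta$ by $\zeta^{q+1}$, use H\"older's inequality, and let $\epsilon\to0$. Finally, if $n\le6$ then $u^{-13/2}$ is not integrable near a zero of the Lipschitz function $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Scale so that $\epsilon=2$. Then $f=1/v$ satisfies $\lap f+f^2\cdot f\ge0$ weakly on $\RR^n$. By Lemma~\ref{integral} the potential $f^2$ is bounded in $L^{13/4}$ on every unit ball. Since $13/4>n/2$, the local maximum principle gives $f\le C$.
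\end{proof}

We use a monotonicity formula of Weiss type \cite{We,DWW}. Set
$$W(x,\rho)=\int_{B_1}\Big(\frac12|Du_{x,\rho}|^2+\log u_{x,\rho}\Big)-\frac12\int_{\partial B_1}u_{x,\rho}^2 .$$
Since $u\in W^{2,2}_{loc}$ and $\log u\in W^{1,2}_{loc}$, we may differentiate and integrate by parts to get
\begin{equation}\label{weiss}
\rho\,\partial_\rho W(x,\rho)=\int_{\partial B_1}(\partial_\nu u_{x,\rho}-u_{x,\rho})^2\ge0.
\end{equation}
By Lemma~\ref{compact}, $W$ is continuous in $(u,x)$, so the density $\Theta(x)=W(x,0+)$ is upper semicontinuous in $(u,x)$. It is finite exactly on $\Sigma$. At $x\in\Sigma$, the functions $u_{x,\rho}$ subconverge as $\rho\to0$. By (\ref{weiss}) each limit is a \emph{stable cone}, that is, a stable solution on $\RR^n$ which is homogeneous of degree one. These are the \emph{tangent cones} at $x$.

\section{Stable Cones in Dimension Seven}\label{conesec}

\begin{lemma}\label{cone}
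The only stable cone in $\RR^7$ is $|x|/\sqrt6$.
\end{lemma}

\begin{proof}
A stable solution which is independent of some variables is stable in the remaining ones. A zero of the cone other than the origin would therefore give, by passing to a tangent cone, a singular stable solution on $\RR^6$. So the cone is $|x|\psi(x/|x|)/\sqrt6$ with $\psi$ smooth and positive. Put $\varphi=1/\psi$. In this proof all integrals and norms use the uniform probability measure on $S^6$. The equation and the optimal constant in Hardy's inequality give
\begin{equation}\label{sphere}
\lap\psi+6\psi=6\varphi,\qquad 6\int\varphi^2\zeta^2\le\int|\nabla\zeta|^2+\frac{25}4\int\zeta^2 .
\end{equation}
Let $N=\varphi+\psi-2\ge0$ and $\nu=\int N$. We suppose that $\nu>0$ and derive a contradiction.

Decompose into spherical harmonics, with eigenvalues $\lambda_j=0,6,14,24,\dots$. The equation says that $\psi_0=\varphi_0=1+\nu/2$, that $\varphi_1=0$, and that $\psi_j=-k_j\varphi_j$ for $j\ge2$, where $k_j=6/(\lambda_j-6)$. In particular $\|\psi_1\|^2=\|N_1\|^2\le7\nu^2$ and $N_2=\varphi_2/4$. Set
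$$a=\|\varphi_2\|^2,\qquad b=\sum_{j\ge3}\|\varphi_j\|^2,\qquad I_p=\int\varphi^{p-2}|\nabla\varphi|^2.$$
From $\int\varphi\psi=1$ we get $\nu+\nu^2/4=\sum k_j\|\varphi_j\|^2$. Also $I_0=-\int\nabla\varphi\cdot\nabla\psi=\sum\lambda_jk_j\|\varphi_j\|^2$. Hence
\begin{equation}\label{c1}
\nu\le\frac{3a}4+\frac b3,\qquad 14\nu\le I_0\le\frac34I_2,\qquad I_0\le\frac{21a}2+8b.
\end{equation}

Multiplying the equation by $\varphi$ and by $\varphi^3$ gives $I_0+6=6\int\varphi^2$ and $3I_2+6\int\varphi^2=6\int\varphi^4$. So the choice $\zeta=\varphi$ in (\ref{sphere}) yields $8I_2\le\int\varphi^2\le1+I_2/8$. Thus
\begin{equation}\label{c2}
14a+24b\le I_2\le\frac8{63},\qquad \nu\le\frac1{147}.
\end{equation}
The choice $\zeta=1-\psi$, for which $\varphi\zeta=\varphi-1$, yields
$$6a+6b\le\frac{729}{64}a+\frac{121}{36}b+86\nu^2 .$$
By (\ref{c1}) and (\ref{c2}), $86\nu^2\le0.44a+0.2b$. It follows that $a>0$ and that $t=b/a$ lies in $[0,5/2]$.

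Choose coordinates in which $\int Nx_ix_j=\nu(\alpha_i+\frac17)\delta_{ij}$. Then $\sum\alpha_i=0$. Let $Y=\sum\alpha_ix_i^2$ and $s=(\sum\alpha_i^2)^{1/2}$. For trace free symmetric matrices, $\int(Ax\cdot x)(Bx\cdot x)=\frac2{63}\operatorname{tr}AB$. Therefore $N_2=\frac{63}2\nu Y$ and $a=504\nu^2s^2$. Since $\nu\le a(9+4t)/12$ and $a\le4/(63(7+12t))$, we obtain
\begin{equation}\label{c3}
s^2\ge\frac{9(7+12t)}{2(9+4t)^2}\ge\frac7{18},\qquad 49\nu s^2\ge\frac7{6(9+4t)}.
\end{equation}
Okumura's inequality \cite{Ok} states that seven numbers with sum zero satisfy $\sum\alpha_i^3\le5s^3/\sqrt{42}$. We have $|\nabla Y|^2=4\sum\alpha_i^2x_i^2-4Y^2$ and $\int NY=\nu s^2$, whence $\int NY^2\ge\nu s^4$. So
$$\int N|\nabla Y|^2\le4\nu s^2\Big(\frac{5s}{\sqrt{42}}+\frac17-s^2\Big)\le\nu s^2,$$
because the bracket is decreasing for $s^2\ge7/18$ and is less than $0.24$ at $s^2=7/18$. Now $|\nabla N|^2=N(\varphi+2+\psi)|\nabla\varphi|^2/\varphi^2$. With $J=I_1+2I_0+I_{-1}$, the Cauchy--Schwarz inequality gives
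$$(14\nu s^2)^2=\Big(\int\nabla N\cdot\nabla Y\Big)^2\le J\nu s^2 .$$
By (\ref{c3}), we conclude that $(9+4t)J\ge14/3$.

On the other hand $I_{-2}=\int|\nabla\psi|^2\le42\nu^2+\frac34I_0\le I_0$, so $I_{-1}\le I_0$. Also $I_1\le\frac34I_0+\frac13I_2$. Thus $J\le\frac{15}4I_0+\frac13I_2$, and (\ref{c1}) and (\ref{c2}) give
$$(9+4t)J\le\frac8{63}F(t),\qquad F(t)=(9+4t)\Big(\frac{15}{16}\cdot\frac{21+16t}{7+12t}+\frac13\Big).$$
The function $F$ is an affine function plus a positive multiple of $1/(7+12t)$, so it is convex. Since $F(0)<29$ and $F(5/2)<36$, we get $(9+4t)J\le32/7<14/3$. This is the contradiction.
\end{proof}

From now on $n=7+\ell$ with $\ell\ge0$. For an affine $\ell$-plane $P$, the function $U_P=\dist(\cdot,P)/\sqrt6$ is called a \emph{cylinder}. Let $\Theta_*$ be its density on $P$. Let $\Sigma_*$ be the set of singular points at which some tangent cone is a cylinder.

\begin{lemma}\label{strat}
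If $n=7$ then $\Sigma=\Sigma_*$. If $n\ge8$ then $\dim_\haus(\Sigma\setminus\Sigma_*)\le n-8$.
\end{lemma}

\begin{proof}
For a stable cone, $W(x,\rho)\to\Theta(0)$ as $\rho\to\infty$, so $\Theta(x)\le\Theta(0)$. By (\ref{weiss}), equality holds only if the cone is also homogeneous about $x$, that is, invariant in the direction $x$. With compactness and upper semicontinuity, these are the hypotheses of Almgren's stratification theorem in the form given by White \cite{Wh}, applied to $e^\Theta$. Its conclusion is that the singular points where no tangent cone is invariant along a $(k+1)$-plane form a set of dimension at most $k$. By Lemma~\ref{cone}, a cone invariant along an $\ell$-plane is a cylinder.
\end{proof}

\section{Solutions Close to a Cylinder}\label{cylsec}

Write $x=(z,y)\in\RR^7\times\RR^\ell$, $r=|z|$ and $\omega=z/r$. Let $P_0=\{z=0\}$ be the axis, $U=r/\sqrt6$, and $L_0=\lap+6/r^2$. Hardy's inequality in $\RR^7$ gives the strict stability
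\begin{equation}\label{hardy}
\int\frac{\zeta^2}{U^2}\le\frac{24}{25}\int|D_z\zeta|^2 .
\end{equation}
We put $\|f\|_{x,\rho}^2=\rho^{-n}\int_{B_\rho(x)}f^2$. We often use that a function with bounded Lipschitz constant and $L^2(B_1)$ norm $d\le1$ is at most $Cd^{2/(n+2)}$ in absolute value.

A \emph{Jacobi field} is a $W^{1,2}_{loc}$ solution of $L_0f=0$. As in \cite{S2}, there are homogeneous Jacobi fields
\begin{equation}\label{modes}
r^{\gamma_j}Y_j(\omega)h(r,y),\qquad \gamma_j=-\tfrac52+\sqrt{\tfrac14+j(j+5)} .
\end{equation}
Here $Y_j$ is a spherical harmonic of degree $j$, and $h$ is a homogeneous polynomial, even in $r$, which solves $h_{rr}+(6+2\gamma_j)h_r/r+\lap_yh=0$. It is determined by $h(0,y)$, which is arbitrary. We have $\gamma_0=-2$, $\gamma_1=0$ and $\frac54<\gamma_2<2$.

Every Jacobi field on a ball about the origin is an $L^2$-orthogonal sum of the fields (\ref{modes}). Indeed, they restrict to eigenfunctions of $\lap+6/r^2$ on $S^{n-1}$. For fixed $j$, a count of dimensions shows that the restrictions of the $h$ span all polynomials in $y$, so these eigenfunctions are complete. The coefficient of a Jacobi field on $\partial B_\rho$ against an eigenfunction of degree $m$ is a combination of $\rho^m$ and $\rho^{2-n-m}$, and the second is excluded by $f/|x|\in L^2_{loc}$.

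The degrees below $\gamma_2$ are $-2,-1,0,1$. In degree one we have the \emph{rotations} $\omega\cdot By$, where $B$ is a matrix, and the fields $r^{-2}h$ with $h$ cubic. If $\bar f$ is the average of a Jacobi field over $\omega$, then $r^2\bar f$ is harmonic when $r$ is read as the radial variable of $\RR^3$. Its $L^2$ norm in $\RR^{3+\ell}$ is a fixed multiple of that of $\bar f$ in $\RR^n$.

The difference $w$ of two solutions $v$ and $V$ solves $\lap w+w/(vV)=0$. This operator is coercive when one solution is stable and the other strictly stable. The next lemma makes use of this fact.

\begin{lemma}\label{energy}
There are $\delta_0,\sigma_0>0$ with the following property. On $B_1$ let $A$ be symmetric and $|A-I|+|J-1|+|V/U-1|\le\delta\le\delta_0$. Let $v\ge0$ satisfy $\int\zeta^2/v^2\le(1+\delta)\int|D\zeta|^2$ for all test functions. Suppose $w=v-V\in W^{1,2}_{loc}$ satisfies
$$\dv(ADw)+\frac{Jw}{vV}=F,\qquad |w|\le\kappa,\qquad \|w\|_{L^2}+\sup r|F|\le d.$$
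Then on $B_{1-\lambda}$ we have
$$\|w\|_{W^{1,2}}\le C\lambda^{-C}d,\qquad \Big\|\frac{w^2}{vV^2}\Big\|_{W^{-1,2}}\le C\lambda^{-C}\kappa^{\sigma_0}d .$$
Consequently, along a sequence with $\delta\to0$, $\kappa\to0$ and $\sup r|F|=o(d)$, the functions $w/d$ subconverge in $L^2_{loc}(B_1)$ to a Jacobi field.
\end{lemma}

\begin{proof}
By (\ref{hardy}) and Cauchy--Schwarz, $\int AD\zeta\cdot D\zeta-J\zeta^2/(vV)\ge\frac1{100}\int|D\zeta|^2$. Testing the equation with $w\chi^2$ and using Hardy's inequality on the term with $F$, we get
$$\int|D(w\chi)|^2+\frac{w^2\chi^2}{r^2}\le C\int w^2|D\chi|^2+Cd^2\int\chi^2 .$$
A cutoff function $\chi$ gives the first estimate and a bound for $\|w/r\|_{L^2}$. Now multiply the cutoff by $\max(r,\tau)^{-2\sigma_0}$. The derivative of this factor contributes at most $C\sigma_0^2\int w^2\chi^2/r^2$, which is absorbed for small $\sigma_0$. Letting $\tau\to0$ gives $\|wr^{-1-2\sigma_0}\|_{L^2}\le C\lambda^{-C}d$.

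On $\{r>\sqrt\kappa\}$ we have $w^2/(vV^2)\le C\sqrt\kappa\,|w|/(rv)$. On $\{r\le\sqrt\kappa\}$ we use the identity
$$\frac{w^2}{vV^2}=\frac wV\Big(\frac1V-\frac1v\Big)$$
and the bound $C\lambda^{-C}\kappa^{\sigma_0}d$ for the $L^2$ norm of $w/V$ there. Since $\zeta/v$ and $\zeta/V$ are controlled in $L^2$ by $D\zeta$, the second estimate follows. The same identity shows that $L_0w/d\to0$ locally in $W^{-1,2}$ along the sequence.
\end{proof}

Define the \emph{excess} by $E(x,\rho)=\min_P\rho^{-1}\|u-U_P\|_{x,\rho}$, where $P$ ranges over the $\ell$-planes through $x$.

\begin{lemma}\label{three}
There are $\theta\in(0,\frac14)$ and $\delta_1>0$ such that if $u$ is stable on $B_\rho(x)$ and $E(x,\rho)\le\delta_1$, then
$$E(x,\theta\rho)\le\tfrac12E(x,\rho)\qquad\hbox{or}\qquad E(x,\theta^2\rho)\ge2E(x,\theta\rho).$$
\end{lemma}

\begin{proof}
Suppose both alternatives fail for $u_i$, with $x=0$, $\rho=1$ and $d_i=E_i(0,1)\to0$. After rotations we may assume that $w_i=u_i-U$ has norm $d_i$. By Lemmas~\ref{compact} and~\ref{energy}, $w_i/d_i$ subconverges to a Jacobi field $f$ with $\|f\|_{0,1}\le1$.

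Off the axis $L_0w_i=w_i^2/(u_iU^2)\ge0$, so $r^2\bar w_i$ is subharmonic there as a function on $\RR^3\times\RR^\ell$. It is continuous and vanishes on the axis, which has codimension three. Hence it is subharmonic throughout, and its mean over any ball centered on the axis is nonnegative. Passing to the limit, the harmonic function $h=r^2\bar f$ satisfies
\begin{equation}\label{sign}
h(0,y)\ge0 .
\end{equation}

The optimal planes at the radii $\theta$ and $\theta^2$ lie within $O(d_i)$ of $P_0$, and tilting $P_0$ changes $U$ to first order by a rotation. So at these radii $E_i(0,\rho)/d_i\to e(\rho)$, where $e(\rho)^2=\sum c_m^2\rho^{2m-2}$. Here $c_m$ is the norm of the part of $f$ of degree $m$, with the rotation removed. Let $e_-(\rho)^2$ be the part of the sum with $m\le0$.

The number $c_1$ is comparable to the size of the cubic Taylor term of $h(0,y)$. Apply (\ref{sign}) at the point with $|y|=\theta$ where this odd polynomial is smallest. We get $c_1\le Ce_-(\theta)+C\theta$, and so
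$$\tfrac12\le e(\theta)\le Ce_-(\theta)+C\theta^{\gamma_2-1}.$$
For small $\theta$ this gives $e(\theta^2)\ge\theta^{-1}e_-(\theta)>2e(\theta)$, a contradiction.
\end{proof}

\begin{lemma}\label{neck}
There is $\beta\in(0,1)$, and for each $\delta>0$ there is $\eta>0$, such that the following holds. Let $u$ be stable with $|u-U|\le\eta$ on $B_4$. For each $x\in B_1$ with $u(x)\le\eta$ there is $s_x\in[0,\frac14]$ such that
\begin{enumerate}
\item[(a)] $|u-U(\cdot-x)|\le\delta\rho$ on $B_\rho(x)$ for $s_x\le\rho\le\frac12$;
\item[(b)] if $s_x>0$, then $W(x,\eta s_x)\le\Theta_*-\eta$;
\item[(c)] if $s_x=0$, then for one plane $P\ni x$ we have $|u-U_P|\le C\rho^{1+\beta}$ on $B_\rho(x)$ for all $\rho\le\frac12$.
\end{enumerate}
In particular $s_x=0$ for $x\in\Sigma_*\cap B_1$.
\end{lemma}

\begin{proof}
Fix $\delta_2$ much smaller than $\delta$ and $\delta_1$, and let $E_k=E(x,\theta^k)$. Then $E_0\le C\eta$. Let $K\ge1$ be the first index with $E_K>\delta_2$ and put $s_x=\theta^K$. If there is none, put $K=\infty$ and $s_x=0$.

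By Lemma~\ref{three}, the sequence $E_k$, $k<K$, is at least halved at each step until this first fails, and is at least doubled at each later step. So $\sum_{k<K}E_k\le4\delta_2$. Consecutive optimal planes differ by at most $C(E_k+E_{k+1})$, and (a) follows. If $K=\infty$, doubling cannot occur, so $E_k\le2^{-k}E_0$. This gives (c).

If $K<\infty$, we claim that $W(x,\eta's_x)\le W(x,s_x)-2\eta'$ for some $\eta'(\delta_2)>0$. Otherwise the functions $u_{x,s_x/\theta}$ subconverge to a solution which, by (\ref{weiss}), is homogeneous on $B_\theta$. Its excess is constant on $(0,\theta]$, with value between $\delta_2$ and $C\delta_2\le\delta_1$. This contradicts Lemma~\ref{three}. For small $\eta\le\eta'$ we have $W(x,s_x)\le W(x,1)\le\Theta_*+\eta'$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{seven}]
The first assertion follows from Lemmas~\ref{strat} and~\ref{neck}. Let $u$ be stable on $\RR^7$. By (\ref{weiss}) and Lemma~\ref{cone}, $u_{x,\rho}\to U$ as $\rho\to\infty$. If $u(x)=0$, then $W(x,\cdot)$ is constant and $u=U(\cdot-x)$.

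Suppose $u>0$. If the first alternative of Lemma~\ref{three} held at a large radius $\rho$, it would hold at $\rho/\theta,\rho/\theta^2,\dots$, contrary to $E(0,\rho)\to0$. So the excess decays like a power, and $w=u-U=O(r^\mu)$ at infinity for some $\mu<1$. Now $L_0w=w^2/(uU^2)=O(r^{2\mu-3})$. By separation of variables, as in \cite{CHS}, $w$ is a finite sum of homogeneous solutions of $L_0f=0$ plus $O(r^{\mu'})$, for any $\mu'>2\mu-1$. The homogeneous solutions of degree in $(-5,1)$ are $b\cdot\omega$, $r^{-2}$ and $r^{-3}$, and the first is removed by a translation. After finitely many steps
$$u=U+c_1r^{-2}+c_2r^{-3}+O(r^{-4}),$$
with the corresponding derivative estimates. Thus $\xi=x_iD_ju-x_jD_iu$ lies in $W^{1,2}(\RR^7)$ and solves $\lap\xi+\xi/u^2=0$. It follows that $|\xi|$ gives equality in (\ref{stab}), so it solves the same equation and is superharmonic. Since $\xi(0)=0$, we have $\xi\equiv0$.
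\end{proof}

\section{The Size of the Singular Set}\label{volsec}

Call a point $x$ \emph{good} for $u$ if there are a ball $B$ about $x$ and a constant $C'$ such that $|\{v<t\}\cap B|\le C't^7$ for all $t>0$ and all stable $v$ in a neighborhood of $u$. The topology is that of locally uniform convergence. The good points form an open set containing $\{u>0\}$.

\begin{lemma}\label{cover}
Let $\mathcal K$ be a closed family of stable solutions on $B_4$, invariant under $u\mapsto u_{x,\rho}$ for $|x|\le1$ and $\rho\le\frac12$. Suppose that for each $u\in\mathcal K$ all points of $\Sigma_*\cap\bar B_1$ are good. Then $M(t)=\sup_{u\in\mathcal K}t^{-7}|\{u<t\}\cap B_1|$ is bounded.
\end{lemma}

\begin{proof}
Let $u\in\mathcal K$. By Lemma~\ref{strat}, the points of $\bar B_1$ which are not good form a compact $\haus^\ell$-null set. Cover it by finitely many balls $B_{\rho_i}(x_i)$ with $|x_i|\le1$, $\rho_i\le\frac12$ and $\sum\rho_i^\ell\le\frac12$. The rest of $\bar B_1$ is compact and good. So for $v\in\mathcal K$ near $u$,
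$$t^{-7}|\{v<t\}\cap B_1|\le C_u+\sum\rho_i^\ell M(t/\rho_i).$$
The members of $\mathcal K$ with $\min_{\bar B_1}u\le1$ form a compact set. Hence $M(t)\le C_{\mathcal K}+\frac12\sup_{s\ge2t}M(s)$ for $t\le1$. Since $M\le|B_1|$ on $[1,\infty)$, the lemma follows by induction over dyadic intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volume}]
By Lemma~\ref{cover}, scaling and covering, it suffices to show that points of $\Sigma_*$ are always good. So let $u$ be as in Lemma~\ref{neck} with $\delta=1/100$. We must prove $|\{u<t\}\cap B_{1/4}|\le Ct^7$ for $t\le\eta$.

Let $\mathcal K$ be the family of solutions with $W(x,1)\le\Theta_*-\eta/2$ for all $|x|\le2$. For these $\Sigma_*\cap\bar B_1$ is empty, so Lemma~\ref{cover} applies. For $x\in\{u<t\}\cap B_{1/4}$ put $\rho_x=\max(s_x,100t)$. If $\rho_x=s_x$, then $u_{x,5c\rho_x}\in\mathcal K$ for a small fixed $c$. This follows from (b) and the continuity of $W$ in the center, which is uniform by Lemma~\ref{compact}. Therefore
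$$|\{u<t\}\cap B_{5c\rho_x}(x)|\le Ct^7\rho_x^\ell .$$
This is also trivially true if $\rho_x=100t$. By Vitali's lemma it remains to prove that $\sum\rho_i^\ell\le C$ for disjoint balls $B_{c\rho_i}(x_i)$, where $x_i=(z_i,y_i)$ and $\rho_i=\rho_{x_i}$.

We show that the balls $B_{c\rho_i/4}(y_i)\subset\RR^\ell$ have bounded overlap. Suppose some of them have a common point, and let $\rho_1$ be the smallest $\rho_i$ among these. If $\rho=|x_i-x_1|>\rho_1$, then (a) gives $U(x_i-x_1)\le t+\rho/100\le\rho/50$. Then $\rho\le2|y_i-y_1|<c\rho_i$, contrary to disjointness. So all these $x_i$ lie in $\bar B_{\rho_1}(x_1)$. They are $c\rho_1$-separated, so their number is bounded.
\end{proof}

Corollary~\ref{measure} follows from Lemma~\ref{compact}, which bounds $D^2u$ and shows that $u\le Ct$ within distance $t\le\rho/4$ of $\Sigma\cap B_\rho$.

\section{Holomorphic Approximations}\label{holosec}

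In this section and the next, $\ell\ge1$. We approximate $u$ by functions which vanish along a whole analytic $\ell$-manifold. The obstruction to improving such an approximation is a term $a(y)r^{-2}$, and we need to control $a$ for complex $y$.

For $X\in\CC^n$ let $\Lambda(X)$ be the sum of the singular values of the real $n\times2$ matrix $(\re X,\im X)$. This is the Lie norm, and $\Lambda(e^{i\phi}X)=\Lambda(X)$. For a small $\epsilon>0$, fixed in Section~\ref{analsec}, put $N(X)=\Lambda(X)+\epsilon|\im X|$ and
$$\dom_\rho=\{X\in\RR^7\times\CC^\ell:N(X)<\rho\},\qquad D_\rho=\{y\in\CC^\ell:(0,y)\in\dom_\rho\}.$$
The set $\dom_\rho$ is convex, its real points form $B_\rho$, and its fiber over $y\in D_\rho$ is a ball $\{r<r_y\}$.

Let $X^k_\mu$ be the space of functions on $\dom_\rho\setminus\{z=0\}$ which are holomorphic in $y$ and have finite norm
$$\sup_{y\in D_\rho}\ \sup_{s\le r_y}\ s^{-\mu}\|f(s\,\cdot,y)\|_{C^{k,1/2}(\{1/2<|z|<1\})} .$$
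We adopt the following convention. Hypotheses are made on $\dom_1$ and $B_1$, conclusions hold on $\dom_{1-\lambda}$ and $B_{1-\lambda}$, and $\lesssim$ means inequality up to a factor $C\lambda^{-C}$ with $C=C(n,\epsilon)$. Each of the boundedly many steps of a proof uses up a fixed fraction of the margin $\lambda$. For example, $\|D_yf\|\lesssim\|f\|$ in $X^k_\mu$ by Cauchy's estimate.

A \emph{model} is a pair $(g,V)$, real at real points, with $g:D_1\to\CC^7$ holomorphic and with \emph{size}
$$\|Dg\|_{C^2(D_1)}+\|V-U\|_{X^3_{5/4}}\le\delta .$$
Here $\delta=\delta(n,\epsilon)$ is small. We associate with it the map
$$\Phi(z,y)=(g(y)+S(y)z,\,y),\qquad S=(I+Dg\,Dg^T)^{1/2}.$$
Let $\lap_\Phi=J^{-1}\dv(AD\,\cdot)$ be the pullback of $\lap$ by $\Phi$. Its coefficients are polynomial in $z$ and holomorphic in $y$, and $|A-I|+|J-1|\le C\delta$. By the choice of $S$, the coefficients of $D_z^2$ agree with those of $\lap_z$ at $z=0$. Define
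$$R=\lap_\Phi V-\frac1V,\qquad L=\lap_\Phi+\frac1{V^2},\qquad L_z=\lap_z+\frac6{r^2} .$$
Then for $k=2,3$,
\begin{equation}\label{gain}
\|(L-L_z)f\|_{X^{k-2}_{\mu-7/4}}\lesssim\|f\|_{X^k_\mu}.
\end{equation}

The proof of the next lemma combines Angenent's parameter trick \cite{An} with a deformation of contours as in \cite{SZ}.

\begin{lemma}\label{extend}
Let $k\in\{2,3\}$ and $F\in X^{k-2}_{-4}$. If $f\in W^{1,2}(B_1)$ solves $Lf=F$ weakly on $B_1$, then $f$ extends to an element of $X^k_{-5/2}$ which solves the same equation and has norm $\lesssim\|f\|_{L^2}+\|F\|_{X^{k-2}_{-4}}$.
\end{lemma}

\begin{proof}
Normalize the right side to be one, and let $\rho=1-\lambda/2$. Since $r^{-3}\in L^2$, (\ref{hardy}) gives $\|f\|_{W^{1,2}(B_\rho)}\lesssim1$.

Fix $x_0+it_0e\in\dom_{1-\lambda}$, with $x_0$ real, $t_0\ge0$, and $e\in P_0$ a unit vector. Write $x=x_ee+x'$ with $x'\perp e$, and let $D'$ be the gradient in $x'$. Define $h\ge0$ on $\bar B_\rho$ by
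$$N(x+ihe)=\sqrt{x_e^2+(|x'|+h)^2}+\epsilon h=\rho .$$
Then $h=0$ on $\partial B_\rho$, and implicit differentiation gives $|D'h|\le(1+\epsilon)^{-1}$ and $|D_eh|\le\epsilon^{-1}$. For a small $c=c(n,\epsilon)$ put $t_1=t_0+c\lambda$ and $\psi=\min(h,t_1)$. Then $\psi=t_1$ on $B_{c\lambda}(x_0)$.

Let $b\in\CC^\ell$ lie within $c\lambda$ of the segment $[0,ie]$. The map $T_b(x)=x+\psi(x)b$ sends $B_\rho$ into $\dom_1$. With $G=(DT_b)^{-T}$, consider the pulled back equation
\begin{multline*}
\mathcal B(f_b,\zeta):=\int\Big(A(T_b)GDf_b\cdot GD\zeta-\frac{J(T_b)}{V(T_b)^2}f_b\zeta\Big)\det DT_b\\
=-\int(JF)(T_b)\,\zeta\det DT_b
\end{multline*}
for $\zeta\in W_0^{1,2}(B_\rho)$. For the model $(0,U)$ and $b=ise$, $0\le s\le1$, we compute
$$\re\mathcal B(\zeta,\bar\zeta)=\int|D'\zeta|^2+\frac{1-s^2|D'\psi|^2}{1+s^2(D_e\psi)^2}|D_e\zeta|^2-\frac{6}{r^2}|\zeta|^2 .$$
By (\ref{hardy}) this is coercive, with a constant depending only on $\epsilon$. Coercivity persists for all models and all our $b$ if $\delta$ and $c$ are small. By the Lax--Milgram lemma there is a unique solution $f_b\in f+W^{1,2}_0(B_\rho)$. It is holomorphic in $b$ and has norm $\lesssim1$.

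For real $b$, the map $T_b$ is a bi-Lipschitz map of $B_\rho$ fixing the boundary, so $f_b=f\circ T_b$. Thus $D_bf_b=t_1D_yf_b$ on $B_{c\lambda}(x_0)$, first for real $b$ and then for all $b$. So there $f_b(z,y)$ depends only on $z$ and $y+t_1b$, and Cauchy's estimate in $b$ bounds its $y$-derivatives. This continues $f$ holomorphically in $y$ to a tube of radius $c^2\lambda^2$ about $[y_0,y_0+it_0e]$. Its values have norm $\lesssim1$ in $W^{1,2}$ of a ball of radius $c\lambda/2$ about $z_0$. If two such tubes meet, their intersection is convex and contains real points. So the continuations agree.

The equation persists by the identity theorem. By Hardy's inequality in $z$, the root mean square of $f$ on a ball of radius $c\lambda r$ at distance $r$ from the axis is $\lesssim r^{-5/2}$. The interior Schauder estimates on such balls, in the slices where $\im y$ is constant, finish the proof.
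\end{proof}

\begin{lemma}\label{axis}
Let $k\in\{2,3\}$ and $f\in X^k_{-5/2}$.
\begin{enumerate}
\item[(a)] If $Lf\in X^{k-2}_{-15/4}$, then $f\in X^k_{-2}$, and the \emph{trace} $a(y)=\lim_{r\to0}r^2f$ exists and is holomorphic.
\item[(b)] There are linear operators $K_0$ and $K_1$, acting on bounded holomorphic $a:D_1\to\CC$ and $p:D_1\to\CC^7$, such that
$$K_0a-ar^{-2}\in X^3_{-7/4},\qquad K_1p-p\cdot\omega\in X^3_{1/4},\qquad LK_0a,\ LK_1p\in X^1_{-3/4}.$$
\item[(c)] If $k=3$ and $Lf\in X^1_{-3/4}$, then $f=K_0a+K_1p+f_0$ with $f_0\in X^3_{5/4}$.
\end{enumerate}
In each case the norms in the conclusion are $\lesssim$ those of the data, and data which are real at real points give results which are real at real points.
\end{lemma}

\begin{proof}
We use the following standard fact \cite{MP}. If $\nu$ is none of the numbers $\gamma_j$ and $-5-\gamma_j$, then $L_z$ is an isomorphism between the scaled H\"older spaces $C^{k,1/2}$ and $C^{k-2,1/2}$ on $\RR^7\setminus\{0\}$ with weights $r^\nu$ and $r^{\nu-2}$. In $(-3,\frac54]$ the excluded values are $-2$ and $0$. Let $\chi(z)$ be a cutoff function supported in $\{r<2c\lambda\}$ and equal to one for $r<c\lambda$. Set $Q_\nu F=\chi L_z^{-1}(\chi F)$, for each $y$ separately. Then $Q_\nu$ maps $X^{k-2}_{\nu-2}$ to $X^k_\nu$, and $L_zQ_\nu F=F$ for $r<c\lambda$.

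Suppose $f\in X^k_\mu$ and $Lf\in X^{k-2}_{\nu-2}$, where $-3<\mu<\nu\le\min(\mu+\frac14,\frac54)$ and $\nu\ne-2,0$. By (\ref{gain}), $L_zf\in X^{k-2}_{\nu-2}$. The function $f-Q_\nu L_zf$ is annihilated by $L_z$ for $r<c\lambda$, so it equals $ar^{-2}+p\cdot\omega+O(r^{\gamma_2})$. Hence $f$ lies in $X^k_\nu$ after we subtract those of these two terms whose degree is in $[\mu,\nu)$. Repeating this step proves (a).

For (b), start from $f=ar^{-2}$ or $f=p\cdot\omega$, and repeatedly replace $f$ by $f-Q_\nu Lf$. The first value of $\nu$ is $-\frac74$ or $\frac14$, respectively. By (\ref{gain}) each step raises the weight of $Lf$ by $\frac14$, or by any smaller amount needed to avoid $\nu=0$. So finitely many steps suffice.

For (c), apply the step used for (a) to $f-K_0a$ until the weight passes $0$. Then subtract $K_1p$ and continue up to $\frac54$.
\end{proof}

We now compare a model with a stable solution $u$. We assume that near $\Phi(B_1)$ the Lipschitz constant of $u$ is at most $C(n)$ and $|u-U|\le\delta|x|$. Put $v=u\circ\Phi$. Then $v-V$ satisfies the equation of Lemma~\ref{energy} with $F=-JR$.

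A \emph{$(d,q)$-approximation} is a model together with a function $w$, real at real points, such that
$$Lw+R=0,\qquad \|R\|_{X^1_{-3/4}}+\|w\|_{X^3_{-2}}\le d,\qquad \|v-V-w\|_{L^2(B_1)}\le qd .$$
Its \emph{trace} $a$ is the trace of $w$, so $|a|\le d$. Note that functions in $X^2_{-2}$ lie in $W^{1,2}_{loc}(B_1)$. Since the axis has capacity zero, equations for them hold weakly across it.

\begin{lemma}\label{linear}
There is $\sigma=\sigma(n)\in(0,1)$ with the following property. If a model satisfies $\|R\|_{X^1_{-3/4}}+\|v-V\|_{L^2}\le d\le1$, there is a solution $w$ of $Lw+R=0$, real at real points, with
$$\|w\|_{X^3_{-2}}\lesssim d,\qquad\|v-V-w\|_{L^2}\lesssim d^{1+\sigma}.$$
Moreover, every $\tilde w\in X^2_{-2}$ satisfies
\begin{equation}\label{compare}
\|w-\tilde w\|_{X^2_{-2}}\lesssim d^{1+\sigma}+\|L\tilde w+R\|_{X^0_{-15/4}}+\|v-V-\tilde w\|_{L^2}.
\end{equation}
\end{lemma}

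\begin{proof}
We have $L(v-V)+R=(v-V)^2/(vV^2)$ and $|v-V|\lesssim d^{2/(n+2)}$. By Lemma~\ref{energy} the right side of this equation has norm $\lesssim d^{1+\sigma}$ in $W^{-1,2}$. Solve $Lw'=(v-V)^2/(vV^2)$ with zero boundary values on a slightly smaller ball, and put $w=v-V-w'$. Now apply Lemmas~\ref{extend} and~\ref{axis}(a), first to $w$ and then to $w-\tilde w$.
\end{proof}

The next lemma is the Newton step. An approximation with small trace can be improved, and the trace changes very little in the process.

\begin{lemma}\label{newton}
Consider a $(d,q)$-approximation of size at most $\delta/2$ whose trace satisfies $|a|\le\vartheta d$ on $D_1$. Assume $d^\sigma\le q\le\vartheta\le\lambda^C/C$. Then on $\dom_{1-\lambda}$ there is an approximation $(g',V',w')$ whose size exceeds the old one by an amount $\lesssim d$, and which satisfies
$$\|R'\|_{X^1_{-3/4}}+\|w'\|_{X^3_{-2}}\lesssim\vartheta^{1/12}d,\qquad \|v'-V'-w'\|_{L^2}\lesssim\vartheta^{1/12}d^{1+\sigma},$$
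and $|a'-a|\lesssim qd$.
\end{lemma}

\begin{proof}
In this proof $O(\cdot)$ is understood in the sense of $\lesssim$. We first move the axis. Write $w=K_0a+K_1p+w_0$ by Lemma~\ref{axis}, and set $g'=g-\sqrt6\,Sp$. Then $\Phi'(z,y)=\Phi(z+\xi,y)$, where $\xi=O(d)$ is affine in $z$ and $\xi(0,y)=-\sqrt6\,p$. The terms of degree zero cancel in
\begin{equation}\label{wtilde}
\tilde w:=w+\xi\cdot D_zV=K_0a+O(dr^{1/4}).
\end{equation}
Let $R_1$ and $L_1$ belong to the model $(g',V)$. The operator $\lap_{\Phi'}-\lap_\Phi$ has coefficients $O(d)$, and those of $D_z^2$ vanish at $z=0$. So $R_1=O(d)$ in $X^1_{-3/4}$, and $(L_1-L)\tilde w=O(d^2)$ in $X^0_{-3}$. Up to coefficients which are $O(d^2)$, this same operator equals the commutator $[\xi\cdot D_z,\lap_\Phi]$. Hence
$$R_1=R+\xi\cdot D_zR-L(\xi\cdot D_zV)+O(d^2r^{-1}).$$
It follows that $L_1\tilde w+R_1=O(d^2)$ in $X^0_{-3}$.

On the real ball we have $v'(z,y)=v(z+\xi,y)$. Since $V=O(1)$ in $W^{2,2}$ and $w=O(d)$ in $W^{1,2}$, we get $\|v'-V-\tilde w\|_{L^2}\lesssim qd$. Let $w_1$ be given by Lemma~\ref{linear} for the model $(g',V)$. By (\ref{compare}), $w_1-\tilde w=O(qd)$ in $X^2_{-2}$. So the trace $a_1$ of $w_1$ satisfies $a_1-a=O(qd)$.

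Decompose $w_1=K_0a_1+K_1p_1+f_0$, using the operators of the model $(g',V)$. Comparing with (\ref{wtilde}) gives $|p_1|\lesssim\vartheta dr^{-2}+dr^{1/4}$ for small $r$. Taking $r=\vartheta^{1/3}$, we get $|p_1|\lesssim\vartheta^{1/12}d$.

Now put $V'=V+f_0$ and $\hat w=K_0a_1+K_1p_1$. Since $f_0=O(d)$ in $X^3_{5/4}$,
\begin{gather*}
R'=R_1+L_1f_0+O(d^2)=-L_1\hat w+O(d^2)\quad\hbox{in }X^1_{-3/4},\\
v'-V'=\hat w+O(d^{1+\sigma})\quad\hbox{in }L^2 .
\end{gather*}
By Lemma~\ref{axis}(b) both are $O(\vartheta^{1/12}d)$, and Lemma~\ref{linear} provides $w'$. Finally $L'\hat w+R'=O(d^2)$ in $X^0_{-15/4}$. So (\ref{compare}) gives $a'-a_1=O(d^{1+\sigma})$.
\end{proof}

The trace nearly vanishes at points where $u$ stays close to a cylinder.

\begin{lemma}\label{gap}
Consider a $(d,q)$-approximation with $d\le q\le c(n)$. Suppose $\hat x=(\hat z,y_1)\in B_{1/3}$, and $|u-U(\cdot-\hat x)|\le\delta s$ on $B_s(\hat x)$ for $d\le s\le\frac12$. If $\delta$ is small, then $|a(y_1)|\le C(n,\epsilon)q^{1/(4n)}d$.
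\end{lemma}

\begin{proof}
Let $f=v-V$, so that $|f|\le Cd^{2/(n+2)}$ on $B_{3/4}$. Since $f(0)=u(g(0),0)\ge|g(0)|/3$, the vector $g(0)$ is small. Hence $x_1=\Phi^{-1}(\hat x)=(z_1,y_1)$ lies in $B_{1/2}$. We have $|v-U(\cdot-x_1)|\le C\delta s$ on $B_s(x_1)$ for $d\le s\le\frac14$, and $|z_1|\le Cd^{2/(n+2)}$. We claim that
\begin{equation}\label{growth}
s^{1/2}\|f\|_{x_1,s}\le Cd\qquad\hbox{for }d\le s\le\tfrac14 .
\end{equation}

If not, there is a sequence with $\delta\to0$ along which the maximum $M$ of the left side satisfies $M/d\to\infty$. Let it be attained at $s$. Then $s\to0$. If $|z_1|/s\to\infty$, then $f=-V(x_1)(1+o(1))$ on $B_{2s}(x_1)$, and the radius $2s$ gives a larger value. So we may assume $z_1/s\to b$. Then $M\le Cs^{3/2}$, so $s/d\to\infty$.

The functions $f_s=s^{-1}f(x_1+s\,\cdot)$ converge locally uniformly to $U-U(\cdot+b)$. For each fixed $\rho>0$ they eventually satisfy $\|f_s\|_{0,\rho}\le\rho^{-1/2}\|f_s\|_{0,1}$. Taking $\rho$ large shows that $b=0$. Since $\|f_s\|_{0,1}=Ms^{-3/2}\gg d$, Lemma~\ref{energy} shows that $f_s/\|f_s\|_{0,1}$ subconverges to a nonzero Jacobi field on $\RR^n$. Its norm at every radius $\rho$ is at most $\rho^{-1/2}$. It is therefore homogeneous of degree $-\frac12$, and there is no such field. This proves (\ref{growth}).

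By Lemma~\ref{axis}, $w=a(y)r^{-2}+O(dr^{-7/4})$ and $|Da|\le Cd$ on $B_{3/4}$. Take $s=q^{1/n}$, which is at least $|z_1|$. Then (\ref{growth}) gives
$$|a(y_1)|s^{-2}\le Cd\,(s^{-7/4}+s^{-1/2}+qs^{-n/2})\le Cds^{-7/4}.\qedhere$$
\end{proof}

\section{Analyticity of the Singular Set}\label{analsec}

For the balls of the norm $\Lambda$, Hadamard's three circles theorem holds on each complex line through the origin. For the sets $D_\rho$ it holds with a small relative error, even when the three radii are very close.

\begin{lemma}\label{circles}
Let $a\not\equiv0$ be bounded and holomorphic on $D_{e^{-t}}$, and put $F(s)=-\log\sup_{D_{e^{-s}}}|a|$. If $0<h\le h'\le2h$ and $\epsilon$ is small, then
$$\frac{F(t+h+h')-F(t+h)}{h'}\le\big(1+C\epsilon\min(1,1/h)\big)\,\frac{F(t+h)-F(t)}{h},$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Choose $y$ with $N(y)=e^{-t-h}$ and $|a(y)|=e^{-F(t+h)}$. For $\zeta\in\CC$,
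$$-\log N(e^{-\zeta}y)=t+h+\re\zeta+\phi(\im\zeta),\qquad |\phi(s)|\le\epsilon\min(1,|s|).$$
The function $\log|a(e^{-\zeta}y)|$ is subharmonic and bounded above on the region $-h<\re\zeta+\phi(\im\zeta)<h'$. Let $\mu$ be the harmonic measure of this region at $0$, and $p$ the mass of its right edge. Then
$$F(t+h)\ge(1-p)F(t)+pF(t+h+h').$$
The region lies in a strip, so $\re\zeta$ and $\re\zeta^2$ have $\mu$-integral zero. The second fact gives $\int|\im\zeta|^2d\mu\le\int(2h+\epsilon|\im\zeta|)^2d\mu$, and so $\int|\im\zeta|\,d\mu\le Ch$. The first then gives
$$ph'-(1-p)h=\int\phi\,d\mu=O(\epsilon\min(1,h)).$$
Thus $(1-p)/p\le(h'/h)(1+C\epsilon\min(1,1/h))$, which proves the lemma.
\end{proof}

\begin{lemma}\label{dichotomy}
Let $0\in\Sigma_*$, with tangent cone $U$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Near $0$, the set $\Sigma$ is the graph of a real analytic function over $P_0$.
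\item[(ii)] Every sequence $\rho_j\to0$ has a subsequence along which all limit points of the sets $\rho_j^{-1}\Sigma_*\cap\bar B_1$ lie in the zero set of a real analytic function $\hat a\not\equiv0$ on $P_0\cap B_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose constants in the following order. Let $c=\beta/3$ and $\eta_2=c\sigma/(4n)$. Let $\eta_1$ be a small multiple of $\eta_2$, depending on $n$, and let $\eta=\eta_1/13$. Next take $\epsilon$ small compared with $\eta$, then $\delta$ as in Section~\ref{holosec}, and finally $t_0$ large.

After one rescaling, Lemma~\ref{neck} applies with this $\delta$. So its conclusion (a) holds at all radii $\rho\le\frac12$ about every point of $\Sigma_*\cap B_1$, and
\begin{equation}\label{flat}
|u-U|\le\rho^{1+2c}\quad\hbox{on }B_{2\rho},\qquad\rho\le e^{-t_0}.
\end{equation}

We rescale approximations along with $u$. Passing from radius $1$ to radius $\rho<1$ replaces each of $u,g,V,w$ by its rescaling $\rho^{-1}f(\rho\,\cdot)$, and $a$ by $\rho^{-3}a(\rho\,\cdot)$. It turns a $(d,q)$-approximation into a $(\rho^{-n}d,q)$-approximation and does not increase the size. Put
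$$T_k=(1+\eta)^k(n+c)t_0,\qquad q_k=e^{-\eta_2T_k},\qquad d_k(t)=e^{nt-T_k}.$$

\emph{Step 1: the iteration.} We construct times $t_k$ with
\begin{equation}\label{invariant}
(n+c)t_k\le T_k,
\end{equation}
and approximations on $\dom_{e^{-t_k}}$. For each $t\ge t_k$, the rescaling of the $k$-th one at radius $e^{-t}$ will be a $(d_k(t),q_k)$-approximation. For $k=0$ we apply Lemma~\ref{linear} to the model $(0,U)$, using (\ref{flat}). Note that (\ref{invariant}) implies
\begin{equation}\label{small}
d_k(t)^\sigma\le q_k^2\qquad\hbox{for }t\le t_k+3\eta_1T_k .
\end{equation}

Given the $k$-th approximation, let $a_k$ be its trace before rescaling, and set
$$G_k(t)=(n-3)t-\log\sup_{D_{e^{-t}}}|a_k| .$$
The rescaled trace at radius $e^{-t}$ has supremum $e^{nt-G_k(t)}$. So $G_k\ge T_k$. Moreover $G_k$ is either identically $+\infty$, or continuous with slope at least one. Let $s_k$ be the first $t\ge t_k$ at which $G_k(t)\ge(1+\eta_1)T_k$. Then $s_k\le t_k+\eta_1T_k$. Put $t_{k+1}=s_k+1/T_k$.

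At radius $e^{-s_k}$ apply Lemma~\ref{newton}, with $\vartheta=e^{-\eta_1T_k}$ and $1-\lambda=e^{-1/T_k}$. The losses are powers of $T_k$. By (\ref{small}) and $\eta<\eta_1/12$, the result is the required next approximation. The changes in the models have a small sum. So the sizes stay below $\delta/2$, and the images of the maps $\Phi$ stay near the origin. The estimate for the traces gives
\begin{equation}\label{agree}
|e^{-G_{k+1}(t)}-e^{-G_k(t)}|\le T_k^Ce^{-(1+\eta_2)T_k}\qquad\hbox{for }t\ge t_{k+1}.
\end{equation}

It remains to check (\ref{invariant}) for $k+1$. Since $\eta T_k$ is large, it suffices to show that $(n+c)t\le T_k$ for $t=s_k-3$. Suppose not. Then $t>t_k$ and $d_k(t)>e^{-ct}$. By (\ref{flat}), Lemma~\ref{gap} applies at radius $e^{-t}$ to every point of $P_0\cap B_{1/3}$. The rescaled trace is thus at most $Cq_k^{1/(4n)}d_k(t)$ on this real ball, and at most $d_k(t)$ on $D_1$. By the two constants theorem it is at most $Cq_k^{c'}d_k(t)$ on $D_{1/4}$, with $c'=c'(n)>0$. For $\eta_1<c'\eta_2/2$ this gives $G_k(s_k-1)\ge(1+\eta_1)T_k$, contrary to the choice of $s_k$.

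\emph{Step 2: convergence.} Put $h_k=s_{k+1}-s_k\ge1/T_k$. If $h_k=1/T_k$ for all $k$, then $t_k$ has a finite limit $t_\infty$. The models converge on $\dom_{e^{-t_\infty}}$ to a model with $u\circ\Phi=V$. As in the proof of Lemma~\ref{gap}, $g(0)=0$. Since $V$ vanishes exactly on the axis, (i) holds.

\emph{Step 3: growth of the steps.} Suppose instead that $h_k>1/T_k$ for some $k$. Then $s_{k+1}>t_{k+1}$, so $G_{k+1}(s_{k+1})=(1+\eta_1)T_{k+1}$. By (\ref{agree}), any two of $G_k$, $G_{k+1}$, $G_{k+2}$ differ by at most one wherever both are defined and one of them is below $(1+2\eta_1)T_k$. With $I_k=\eta(1+\eta_1)T_k$ we therefore have
$$G_k(s_{k+1})-G_k(s_k)\le I_k+1 .$$
The inequality of Lemma~\ref{circles} also holds for $G_k$, since it holds for the increasing linear term. Put $m_k=\min(1,1/h_k)$. For $h_k\le h'\le2h_k$ we get
$$G_{k+2}(s_{k+1}+h')\le(1+\eta_1)T_{k+1}+2+\frac{h'}{h_k}(1+C\epsilon m_k)(I_k+1).$$
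The threshold which defines $s_{k+2}$ is $(1+\eta_1)T_{k+1}+(1+\eta)I_k$. Hence, with an absolute constant $C$,
$$h_{k+1}\ge(1+\eta)\big(1-C\epsilon m_k-C/I_k\big)h_k\ge(1+\eta/2)h_k .$$
In particular $h_{k+1}>1/T_{k+1}$, and the argument repeats. So $h_k$ grows geometrically, and $\sum(m_k+1/I_k)$ converges. The first inequality then shows that $T_k/h_k$ is bounded.

\emph{Step 4: the limit.} Given a small $\rho=e^{-t}$, choose $k$ with $s_k\le t<s_{k+1}$ and put
$$\hat a_\rho=a_k(\rho\,\cdot)\big/\sup_{D_\rho}|a_k| .$$
By Step 3, $G_k(t)\le(1+2\eta_1)T_k$. If we define $G_k$ with $\Lambda$-balls instead, it becomes concave by Hadamard's theorem. Its slope beyond $s_k-2$ is then at most its mean slope on $[s_{k-1}+1,s_k-2]$, which is at most $CT_k/h_{k-1}$. Since $\Lambda\le N\le(1+\epsilon)\Lambda$, the functions $\hat a_\rho$ are uniformly bounded on $D_4$. Their supremum on $D_1$ is one. So along any sequence $\rho_j\to0$ they subconverge to a holomorphic $\hat a\not\equiv0$.

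If $\rho(z,y)\in\Sigma_*$ with $|(z,y)|\le1$, then $|z|\le C\rho^{2c}$ by (\ref{flat}). By (\ref{small}), Lemma~\ref{gap} applies at radius $4\rho$ and gives
$$|\hat a_\rho(y)|\le C\exp\Big(2\eta_1T_k-\frac{\eta_2}{4n}T_k\Big).$$
This tends to zero, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{analytic}]
Let $\Sigma'$ be the set of singular points near which $\Sigma$ is not an embedded real analytic $\ell$-manifold. It is relatively closed. By Lemma~\ref{strat} it suffices to show that $\haus^s(Z)=0$ for $Z=\Sigma'\cap\Sigma_*$ and $s>\ell-1$.

If $\haus^s(Z)>0$, the density theorem for Hausdorff content \cite[2.10.19]{Fe} gives $x\in Z$ and $\rho_j\to0$ such that $\rho_j^{-s}\haus^s_\infty(Z\cap\bar B_{\rho_j}(x))$ is bounded away from zero. At $x$, alternative (ii) of Lemma~\ref{dichotomy} holds. The zeros of $\hat a$ in $P_0\cap\bar B_1$ form a compact set of dimension at most $\ell-1$. Cover it by finitely many open balls for which the sum of the $s$-th powers of the radii is as small as we like. Along the subsequence, these balls eventually cover $\rho_j^{-1}(Z-x)\cap\bar B_1$. This is a contradiction.
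\end{proof}

\Rem We have not classified the stable cones in dimensions $n\ge8$, and we do not know whether $\Sigma'$ has locally finite $(n-8)$-dimensional measure.

\end{document}
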